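# Strongly aperiodic tile sets of the hyperbolic plane have no invariant measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite set of tiles with local matching rules in the hyperbolic plane which admits an isometry-invariant random tiling also admits a tiling with a symmetry of infinite order. In particular, no strongly aperiodic subshift of finite type over a hyperbolic surface group has an invariant probability measure. For reflection groups of compact hyperbolic polygons it follows that every strongly aperiodic set of tiles of the Davis complex becomes unbalanced after collaring.

## §0 Introduction

In [DS] Dranishnikov and Schroeder tiled the Davis complex of every Coxeter group in such a way that no limit of the tiling has a symmetry. Unlike the aperiodic tilings of Block and Weinberger [BW], their tilings are balanced: aperiodicity is not caused by a surplus of tabs over blanks. They asked when such a set of tiles is itself strongly aperiodic, so that the matching rules alone exclude symmetry.

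Limit aperiodic colorings are now known to exist on all countable groups [GJS]. Strongly aperiodic matching rules exist in $\mathbf H^2$ [GS], on surface groups [CGS], and on all one-ended hyperbolic groups [CGR]. These rules arrange the tiles along horospheres. Every tiling then singles out a point at infinity, so the space of tilings has no invariant probability measure. On the other hand, Bowen, Holton, Radin and Sadun [BHRS] (see also [Bo]) found tiles of $\mathbf H^2$ which have an invariant measure and admit no cocompact tiling. The existence of an invariant measure is a strong form of balance. It says that no weight function, however large its range, is positive on all tiles.

We show that in $\mathbf H^2$ strong aperiodicity and an invariant measure cannot be combined. No assumption is made on the measure. In the Euclidean plane the situation is opposite, since there every nonempty tiling space has an invariant measure. The familiar obstructions to strong aperiodicity are the presence of several ends [P], [C] and an undecidable word problem [J]. Neither is present here.

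As in [P] and [C], the periodic tiling is obtained by cutting and pasting. The difficulty is that our cuts are infinite, and two tilings need not agree along any infinite curve. We take two random tilings that agree along a long segment and try to fill the gaps beyond its ends with pieces of other tilings. Suppose that this is possible only to a finite depth. Comparing several ways of starting the filling, we find that the depth can be read, to high precision, from a bounded number of segments. It then carries more information than these segments contain, which is a contradiction.

The filling problem is set up on a planar tree in §1 and randomized in §2. In §3 we prove an entropy lemma which overcomes the constraints imposed by the planar order. Periodic fillings are constructed in §4 and applied to tilings, surface groups and Davis complexes in §5.

## §1 Assemblies on a planar tree

Let $F$ be the free group of rank $10^4$ and let $T$ be its Cayley tree, of valence $q+1=2\cdot10^4$. A cyclic order of the generators and their inverses defines a proper embedding of $T$ in the plane. The closures of the complementary components are called *faces*. The group $F$ permutes the faces.

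Let $A$ be a finite set of colors. The group acts on $A^F$ by $(gx)(v)=x(g^{-1}v)$. We fix a closed invariant set of colorings $X\subset A^F$.

DEFINITION. An *assembly* is a choice of a coloring $x_f\in X$ for every face $f$. It is *consistent at a vertex* $v$ if $x_f(v)$ is the same for all faces $f$ containing $v$. It is *$\gamma$-periodic* if $x_{\gamma f}=\gamma x_f$ for all $f$.

Paths have no backtracking. A *word* is a finite path or a ray together with colors on its vertices. A coloring *contains* a word if it has these colors.

Fix an integer $k$ and put $m=2k+2$. Let $\sigma$ be a path of length at least $m$ with an endpoint $z$. The *tip* of $\sigma$ at $z$ consists of the $k$ edges nearest to $z$. Let $e$ be the next edge. We denote by $T(\sigma,z)$ the half-tree which is cut off by $e$ and contains $z$. Its *root* is its vertex on $e$.

DEFINITION. Let $x,x'\in X$ agree along $\sigma$. Their *depth* at $z$ is the supremum $D_z\in\{0,1,\dots,\infty\}$ of the numbers $n$ with the following property. Each of the two ways of putting $x$ and $x'$ on the two faces along $e$ extends to an assembly which is consistent at all vertices of $T(\sigma,z)$ at distance less than $n$ from the root.

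If $D_z=\infty$, compactness gives assemblies that are consistent on all of $T(\sigma,z)$.

**Lemma 1.** *Let $\sigma_0,\dots,\sigma_j$ be rays or paths of length at least $m$ issuing from $z$, with distinct tips and listed in cyclic order, where $\sigma_0$ is finite. Let $x_{i-1}$ and $x_i$ agree along $\sigma_i$, with indices taken modulo $j+1$. Suppose that for every finite $\sigma_i$ with $i\geq1$ these two colorings have depth at least $n$ at its far end. Then there is an assembly with $x_j$ and $x_0$ on the faces along the edge $e$ of $\sigma_0$, with $x_0$ on the side of $\sigma_1$, which is consistent on $T(\sigma_0,z)$ at distance less than $n+1$ from the root.*

*Proof.* Extend all paths to rays and put $x_i$ on the faces of the sector between $\sigma_i$ and $\sigma_{i+1}$. The half-trees at the far ends of the finite paths $\sigma_i$, $i\geq1$, are disjoint. They lie in $T(\sigma_0,z)$ and do not contain its root. On them we substitute the assemblies given by the hypothesis.

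Consider any other vertex $v$ of $T(\sigma_0,z)$. If it lies on no $\sigma_i$, all its faces belong to one sector. Otherwise the paths through $v$ are cyclically consecutive, and the faces at $v$ belong to sectors adjacent to these paths. The colorings of these sectors agree at $v$. ∎

Let $c$ be a word starting at $z$. The tips at $z$ which avoid the first edge of $c$ are linearly ordered from left to right. Let $\tau$ be one of them. A *right exit* is a path of length $m$ from $z$ which avoids the first edge of $c$ and whose tip is strictly to the right of $\tau$. *Left exits* are defined in the same way. We use the convention $\sup\emptyset=-1$.

Suppose that $c$ is infinite. Let $M^+(x,\tau,c)$ be the supremum of the depth of $x$ and $y$ at the far end of $\sigma'$. The supremum is over all right exits $\sigma'$ and all $y\in X$ which contain $c$ and agree with $x$ along $\sigma'$. Define $M^-$ by left exits, and put $M=\min(M^-,M^+)$.

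A *continuation* at $z$ is a pair $E=(\rho,c)$. Here $\rho$ is a finite word of length at least $m$ starting at $z$, and $c$ is an infinite word prolonging $\rho$. If $y$ contains $\rho$, we write $M(y,E)=M(y,\tau_\rho,c)$, where $\tau_\rho$ is the tip of $\rho$ at its far end. Put
$$K^+(x',\tau,E)=\sup\ \min\bigl(\text{depth of }x'\text{ and }y\text{ at the far end of }\sigma',\ M(y,E)\bigr).$$
The supremum is over all right exits $\sigma'$ at $z$, taken with respect to $\rho$, and all $y\in X$ which contain $\rho$ and agree with $x'$ along $\sigma'$. Define $K^-$ by left exits, and put $K=\min(K^-,K^+)$. Note that $K^+$ is nonincreasing and $K^-$ is nondecreasing in $\tau$.

**Lemma 2.** *Let $x$ and $x'$ agree along a path $\sigma$ with tip $\tau$ at $z$.*

*(1) If an infinite word $c$ prolongs $\sigma$ beyond $z$, then $D_z\geq1+\min\bigl(M(x,\tau,c),M(x',\tau,c)\bigr)$.*

*(2) If $E=(\rho,c)$ prolongs $\sigma$ beyond $z$ and $x$ contains $\rho$, then $D_z\geq1+\min\bigl(M(x,E),K(x',\tau,E)\bigr)$.*

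*Proof.* (1) Take an exit $\sigma'$ with its coloring $y$ for $x$ on one side of $\tau$. Take an exit $\sigma''$ with its coloring $y'$ for $x'$ on the other side. Apply Lemma 1 to $\sigma,\sigma',c,\sigma''$ and $x,y,y',x'$. Exchanging the sides gives the other placement of $x$ and $x'$.

(2) Take $\sigma'$ and $y$ as in the definition of $K^+$ or $K^-$. By (1), the depth of $x$ and $y$ at the far end of $\rho$ is at least $\min(M(x,E),M(y,E))$. Apply Lemma 1 to $\sigma,\rho,\sigma'$ and $x,y,x'$. The two signs give the two placements. ∎

## §2 Random paths

From now on $\mu$ is an $F$-invariant probability measure on $X$. All asymptotic notation refers to $k\to\infty$. We use the standard properties of entropy $H$ and mutual information $I$, see [CT]. Among them is
$$H(B\mid Y)\leq I(U;V\mid Y)+H(B\mid U,Y)+H(B\mid V,Y).\tag{1}$$
By compactness of $X$, the functions of §1 are Borel. An object *seen from* a vertex is its translate under the element that takes this vertex to the identity. Words are recorded as sequences of steps and colors.

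Take $x$ with law $\mu$ and an independent uniformly random path. By invariance, this description is valid from every vertex of the path. The steps and colors form a stationary process with a finite alphabet. If $h$ is its entropy rate, a word of length $\ell$ has entropy $h\ell+o(\ell)$. Given an adjacent infinite word, it has entropy $h\ell+O(1)$. Hence
$$\text{two adjacent parts of this word, one of length }O(k),\text{ have mutual information }o(k).\tag{2}$$

Let $\sigma$ be such a path of length $m$, with ends $z,z'$, and let $w$ be its word in $x$. Let $x'$ be an independent sample from $\mu$ conditioned to contain $w$. The law of the *random pair* $(x,x',\sigma)$ is symmetric in $x,x'$ and in $z,z'$. Its two depths are denoted by $D_z$ and $D_{z'}$.

A *random ray* at an end of a word of length $m$ is obtained as follows. We sample a new coloring from $\mu$ conditioned to contain the word, and read it along a uniformly random ray prolonging the word.

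To obtain a *random continuation* $(\rho,c)$ of $x$ at $z$, we prolong $\sigma$ beyond $z$ by a uniformly random path. Its length is $2m$ or $3m$, with equal probabilities. The word $\rho$ is read from $x$ along this path, and $c$ is a random ray for the last $m$ edges of $\rho$.

**Lemma 3.** *Let a random variable $S$ determine an edge at $z$. Let $\tau$ be a random tip avoiding this edge, with $H(\tau\mid S)\geq k\log q-o(k)$. Let $\mathcal G_i$ be at most $q^{k/2}$ events. Then the following holds outside a set of probability $o(1)$. If $\mathcal G_i$ occurs, there are outcomes in $\mathcal G_i$ with the same value of $S$ whose tips lie strictly to the left and strictly to the right of $\tau$.*

*Proof.* Given $S$, mark for every $i$ the leftmost and the rightmost tip that occur together with $\mathcal G_i$ with positive conditional probability. At most $2q^{k/2}$ tips are marked. If $\tau$ is marked with probability $p$, then $H(\tau\mid S)\leq(1-p/2)k\log q+O(1)$. Thus $p=o(1)$. ∎

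The next lemma says that the term $M(x,E)$ in Lemma 2(2) can be made large.

**Lemma 4.** *There is $p_0>0$ such that for all large $k$ the random pair has the following property with probability at least $4/5$. Choose independent random continuations of $x$ and of $x'$ at both ends. Then, with conditional probability at least $p_0$, all four values of $M$ are at least $\max(D_z,D_{z'})$.*

*Proof.* Put $\eta=1/100$. For a random variable $V$ with values in $\{-1,0,\dots,\infty\}$, let $[V]_\eta$ be the largest $v$ with $\mathbf P(V\geq v)\geq\eta$. Then $\mathbf P(V>[V]_\eta)<\eta$.

Fix $x$ and $z$, and let the rest of the random pair vary. Let $\tau'$ be the tip at $z'$ and let $c'$ be a random ray at $z'$. Define successively, for all vertices $z$,
$$Q_1(z)=[D_{z'}]_\eta,\qquad Q_2(z)=[M(x,\tau',c')]_{\eta^2},$$
$$Q_3(z)=[Q_2(z')]_{\eta/2},\qquad Q_4(z)=[Q_3(z')]_\eta .$$

We first show that $Q_1(z)\leq Q_3(z)$ outside a set of probability $2\eta+o(1)$. Read $c$ from $x'$ along a uniformly random ray prolonging $\sigma$ beyond $z$. By (2), $I(\tau;c\mid x)\leq I(w;c)=o(k)$. Apply Lemma 3 to $S=(x,c)$ and the single event $D_{z'}\geq Q_1(z)$. Outside a set of probability $o(1)$, this event implies $M(x,\tau,c)\geq Q_1(z)$.

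Looking from $z'$, we see that $M(x,\tau,c)\leq Q_2(z')$ outside a set of probability $\eta^2$. For every $x$ the event has conditional probability at least $\eta$. By Markov's inequality, for $x$ outside a set of measure $2\eta+o(1)$, we have $Q_2(z')\geq Q_1(z)$ with conditional probability at least $\eta/2$. This is the claim.

It follows that, outside a set of probability $8\eta+o(1)$,
$$D_{z'}\leq Q_1(z)\leq Q_3(z)\leq Q_4(z'),$$
and the same holds with the ends exchanged. Then at each end $\max(Q_3,Q_4)\geq\max(D_z,D_{z'})$. This holds for both $x$ and $x'$ with probability at least $1-16\eta-o(1)>4/5$.

Forbidding one initial edge lowers the probability of an event for a random path by at most $1/(q+1)=\eta^2/2$. Build a continuation in blocks of length $m$. A continuation of length $2m$ has $M\geq Q_3(z)$ with probability at least $(\eta^2/2)^2$. One of length $3m$ has $M\geq Q_4(z)$ with probability at least $(\eta^2/2)^3$. The four continuations are independent given the pair, and the lemma follows. ∎

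## §3 Monotone functions of a path

The functions $K^\pm$ are monotone in the direction of a path. We show that such a function carries almost no information about the direction, provided that it can also be computed at the other end of the path.

**Lemma 5.** *Let $x$ have law $\mu$ and let $\tau$ be an independent uniformly random path of length $k$, both seen from its initial vertex. Let $x_i$ denote $x$ seen from the $i$-th vertex of $\tau$. Let $E$ be a random variable which determines an initial edge avoided by $\tau$, and suppose that $H(\tau\mid x,E)\geq k\log q-o(k)$.*

*Let $B$ be a random integer in $[0,e^{Ck}]$, where $C$ is a constant. Suppose that $B=\varphi(x,E,\tau)$ whenever $B\neq0$, where $\varphi$ is always nondecreasing or always nonincreasing in $\tau$. If $H(B\mid x_k)=o(k)$, then $H(B\mid x,E)=o(k)$.*

*Proof.* Assume that $H(B\mid x,E)\geq\varepsilon k$ for infinitely many $k$. Then, with probability bounded away from zero, $B$ takes a nonzero value whose conditional probability given $(x,E)$ is at most $e^{-\varepsilon k/2}$.

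Put $n=\lfloor\varepsilon k/(4\log q)\rfloor$. For every initial segment of length $n$, mark the smallest and the largest value of $\varphi$ on its extensions. There are $O(e^{\varepsilon k/4})$ marked values. So the event that $B$ is nonzero and unmarked has probability bounded away from zero. We condition on this event for the rest of the proof. We still have
$$H(\tau\mid x,E),\ H(\tau\mid x_k)\geq k\log q-o(k),\qquad H(B\mid x_k)=o(k).\tag{3}$$

Let $s_1,\dots,s_k$ be the steps of $\tau$. We call $P_i=(x,E,s_1,\dots,s_i)$ the *past* of length $i$. For $1\leq i\leq n$ let $J(P_i)$ be the smallest interval of integers containing the conditional support of $B$. Since $B$ is unmarked, for $i<n$ the intervals $J(P_is)$ of the one-step extensions are disjoint. They follow the order of the edges $s$, which is the cyclic order at the $i$-th vertex cut at the incoming edge.

Continue a past $P$ uniformly at random to length $k$, and then sample an integer from the conditional law of $B$ given $x_k$. (We fix a version of this law defined for every coloring.) Let $\nu_P$ be the resulting distribution. For a past of length $i$ it depends only on $(x_i,s_i)$. Put $f(P)=\nu_P(J(P))$, with $f(P)=0$ for extensions of probability zero. For $i\leq i'\leq n$,
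$$f(P_i)\text{ is the average of the numbers }\nu_P(J(P_i))\geq f(P)\text{ over the extensions }P\text{ of length }i'.\tag{4}$$

Claim 1: *The variables $\theta_i=-\log f(P_i)$ satisfy $\mathbf E\theta_i=o(k)$ and $\sum_{i<n}\mathbf E|\theta_{i+1}-\theta_i|=o(k)$.*

The law of $(s_{i+1},\dots,s_k,B)$ given $P_i$ is supported on $B\in J(P_i)$. So $\theta_i$ is at most its relative entropy with respect to the sampling just described. By (3), the expectation of this relative entropy is
$$(k-i)\log q-H(s_{i+1},\dots,s_k\mid P_i)+H(B\mid x_k)=o(k).$$

Let $p$ be the law of $s_{i+1}$ given $P_i$, and put $r(s)=f(P_is)/(qf(P_i))$. By (4), $r$ has total mass at most one. At $s=s_{i+1}$ we have
$$\theta_{i+1}-\theta_i=\log(p/r)-\log(qp).$$
The conditional expectations of both logarithms are relative entropies. The expectations of the second logarithm sum to $o(k)$ by (3). Those of the first also sum to $o(k)$, because $\theta_1\geq0$ and $\mathbf E\theta_n=o(k)$. By Pinsker's inequality, a log-likelihood ratio with mean $\delta$ has mean absolute value at most $\delta+\sqrt{2\delta}$. Summing over $i$ proves the claim.

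Fix a large integer $j$ and choose $i$ uniformly at random with $j<i<n$.

Claim 2: *With probability tending to one, every extension $P$ of $P_{i-j}$ of length $i+1$ satisfies*
$$f(P)=(1+o(1))f(P_i),\qquad \nu_P(J(P_{i-j}))=(1+o(1))f(P_i).$$

By (3), the $j+1$ steps after $P_{i-j}$ are asymptotically uniform. By Claim 1, $f$ changes along them by a factor tending to one in probability. There are only $q^{j+1}$ extensions, so the first assertion holds for all of them at once. The second follows from the first and (4).

Claim 3: *If $j$ is large enough, then with probability at least $0.99$ the interval $J(P_{i-j})$ contains all integers within distance $|J(P_i)|$ of $J(P_i)$.*

The intervals are nested and have between $1$ and $e^{Ck}$ elements. Hence the mean of $\log(|J(P_{i-j})|/|J(P_i)|)$ is $O(j)$. It exceeds $j^2$ with probability $O(1/j)$.

Consider disjoint subintervals of relative length at least $e^{-j^2}$. Only $O(j^2)$ of them can lie within their own length of an end of the whole interval, since their distances from that end grow geometrically. With probability tending to one, each extension of length $i$ has conditional probability at most $2q^{-j}$. This proves the claim.

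Put $W=(\lfloor\theta_1+u\rfloor,\dots,\lfloor\theta_n+u\rfloor)$. By Claim 1 and averaging over $u\in[0,1]$, we can choose $u$ so that the expected total variation of this sequence is $o(k)$. Its first term has mean $o(k)$. Therefore $H(W)=o(k)$, and (3) gives
$$H(\tau\mid x_k,B,W)\geq k\log q-o(k).$$
By the chain rule, the step $s_i$ is asymptotically uniform on its $q$ possible values given
$$Z=(x_k,s_{i+1},\dots,s_k,B,W).$$

Take two outcomes that are conditionally independent given $Z$, with pasts $P_i$ and $P_i'$. Seen from the $i$-th vertex they have the same coloring and the same outgoing edge $s$. Their incoming edges $\alpha,\alpha'$ are asymptotically independent and uniform. So with probability more than $1/2$ there is an edge $s'$ separated from $s$ by $\alpha$ and $\alpha'$ in the cyclic order. We may assume that Claims 2 and 3 hold for both outcomes.

The edges $s,s'$ come in opposite orders for the two pasts. Both $J(P_is)$ and $J(P'_is)$ contain $B$. Hence $J(P_is')$ and $J(P'_is')$ lie on opposite sides of $B$ and are disjoint.

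By symmetry we may assume that $|J(P'_i)|\leq|J(P_i)|$. These two intervals meet, so $J(P'_i)\subset J(P_{i-j})$ by Claim 3. Since $\nu_{P_is'}=\nu_{P'_is'}$, we obtain
$$\nu_{P_is'}(J(P_{i-j}))\geq f(P_is')+f(P_i's').$$
The outcomes have the same $W$, so $f(P_i')\geq f(P_i)/e$. The right side is therefore at least $(1+1/e-o(1))f(P_i)$. This contradicts Claim 2. ∎

## §4 Periodic assemblies

**Proposition 1.** *For all large $k$ the random pair has $D_z=D_{z'}=\infty$ with probability at least $1/2$.*

*Proof.* Assume that this fails for infinitely many $k$. Choose the four continuations of Lemma 4. Let $\mathcal G$ be the event that at least one depth is finite and all four values of $M$ are at least $\max(D_z,D_{z'})$. Then $\mathbf P(\mathcal G)\geq p_0/4$.

Each of the four continuations gives a variable $S$ and a number $K$. For the continuation $E$ of $x$ at $z$ these are
$$S=(x'\text{ seen from }z,\ E),\qquad K=K(x',\tau,E).$$
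The other three cases are symmetric. By Lemma 2(2), on $\mathcal G$ we have
$$K\leq D_z,\quad\text{with strict inequality if }D_z<\infty.\tag{5}$$
Given $w$, the continuation $E$ is independent of $(x',\sigma)$. Its ray depends only on its finite word. So (2) gives $H(\tau\mid S)\geq k\log q-o(k)$.

Fix a large integer $R$, independent of $k$, and put $N=\lfloor q^{k/8}\rfloor$. We construct nested partitions $\mathcal P_0,\dots,\mathcal P_R$ of $\{-1,0,\dots,\infty\}$ into intervals. The partition $\mathcal P_0$ is trivial. To pass to the next one, cut every interval at the quantiles of the law of $D_z$ into at most $2N+1$ pieces. Each piece is a single point or has at most $1/N$ of the mass of the interval. Number the pieces of every partition in increasing order, starting from $1$.

Claim: *For every $r\leq R$ there is an event $\mathcal G_r\subset\mathcal G$ with $\mathbf P(\mathcal G\setminus\mathcal G_r)=o(1)$ on which $D_z$, $D_{z'}$ and the four numbers $K$ lie in one piece of $\mathcal P_r$. Let $B_r$ be the number of this piece on $\mathcal G_r$ and $0$ elsewhere. Then $H(B_r\mid S)=o(k)$ for each of the four variables $S$.*

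This is clear for $r=0$. Suppose that it holds for some $r<R$. Outside a set of probability $o(1)$, the value $B_r$ belongs to a list of at most $q^{k/4}$ values determined by $S$. So the piece of $\mathcal P_{r+1}$ containing $D_{z'}$ belongs to a list of at most $q^{k/2}$ pieces. Apply Lemma 3 to the events that $\mathcal G_r$ occurs and $D_{z'}$ lies in a given item of this list.

We obtain outcomes in $\mathcal G$ with tips on both sides of $\tau$, with the same $S$, and with $D_{z'}$ in the same piece. Their paths and their colorings $x$ are admissible as $\sigma'$ and $y$ in the definition of $K^\pm$, and they satisfy $M(x,E)\geq D_{z'}$. Hence the piece of $K$ is not lower than the piece of $D_{z'}$. By (5), it is not higher than the piece of $D_z$. Using all four continuations, we see that the six numbers lie in one piece outside a set of probability $o(1)$. This defines $\mathcal G_{r+1}$.

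Let $Y$ be $x'$ seen from the $k$-th vertex of $\sigma$, counted from $z$. Let $E'$ be the continuation of $x$ at $z'$. Let $U$ consist of $E$ and the first $k$ steps of $\sigma$. Let $V$ consist of $E'$ and the remaining steps. By the chain rule and (2),
$$I(U;V\mid Y)\leq O(1)+I(E;w)+I(E';w,E)=o(k).$$
The pair $(Y,U)$ determines the number $K$ of $E$, and $(Y,V)$ determines that of $E'$. Either number determines $B_{r+1}$ once we know whether $\mathcal G_{r+1}$ occurs. By (1), $H(B_{r+1}\mid Y)=o(k)$.

Write $B_{r+1}=B^++B^-$, where $B^+=B_{r+1}$ if $K=K^+$ and $B^+=0$ otherwise. When $B^\pm$ is nonzero, it is the number of the piece containing $K^\pm(x',\tau,E)$. This is a monotone function of $\tau$, bounded by $(2N+1)^R=e^{O(k)}$. Also $H(B^\pm\mid Y)\leq H(B_{r+1}\mid Y)+\log2$. Lemma 5, applied to $x'$, gives $H(B^\pm\mid S)=o(k)$. The claim is proved.

On $\mathcal G_R$ one of the inequalities (5) is strict, so the common piece is not a single point. Every nonzero value of $B_R$ therefore has probability at most $N^{-R}$, and
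$$H(B_R)\geq(p_0/4-o(1))\,R\log N .$$

Now let $S,S'$ be the two variables at the end $z$. Let $Z$ consist of $w$ and the finite words of the two continuations at $z$. Given $Z$, the colorings $x,x'$ and the two rays are independent. Hence $S$ and $S'$ are independent given $Z$. By (1) and the claim,
$$H(B_R)\leq H(Z)+o(k)\leq C_0k,$$
where $C_0$ depends only on $q$ and $|A|$. For large $R$ the two bounds are incompatible. ∎

**Theorem 1.** *If $X$ has an invariant probability measure, then there is an everywhere consistent assembly which is $\gamma$-periodic for some $\gamma\in F\setminus\{e\}$. Moreover, $\langle\gamma\rangle$ acts freely on the faces.*

*Proof.* With probability $1-2/q$ there are edges on both sides of $\sigma$ at its middle vertex. By Proposition 1, we can fix such a path so that the set
$$\mathcal E=\{(x,x')\mid x=x'\text{ along }\sigma,\ D_z=D_{z'}=\infty\}$$
has positive $\mu\times\mu$ measure. This set is symmetric.

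We may assume that the middle vertex is the identity. Let $u,v$ be its neighbors on opposite sides of $\sigma$, and put $g=vu^{-1}$. Extend $\sigma$ to a line $\ell$. It crosses the axis of $g$ and meets it only at the identity. So the lines $g^i\ell$ are disjoint.

Apply the Poincaré recurrence theorem to the transformation $(g,g^{-1})$ of $X\times X$. We obtain $n\geq1$ and $(x,x')\in\mathcal E$ with $(g^nx,g^{-n}x')\in\mathcal E$. Put $\gamma=g^{2n}$. Then $(x',\gamma x)\in g^n\mathcal E$.

The lines $g^{ni}\ell$ divide the faces into strips. Put the colorings
$$\dots,\ x,\ x',\ \gamma x,\ \gamma x',\ \dots$$
on the consecutive strips, with $x'$ between $\ell$ and $g^n\ell$. Consistency can fail only in the two half-trees belonging to each path $g^{ni}\sigma$. These half-trees are disjoint, and the adjacent colorings have infinite depth there. Substitute consistent assemblies on them for $i=0,1$, and extend this choice by powers of $\gamma$. Since $\gamma$ shifts the strips, no nontrivial power of it fixes a face. ∎

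## §5 Tilings of the hyperbolic plane

Let $G$ be the group of orientation preserving isometries of $\mathbf H^2$.

DEFINITION. A *set of tiles* consists of finitely many prototiles and a finite list of allowed pairs of touching tiles, both taken up to the action of $G$. A prototile is a compact connected set which is the closure of its interior. It may carry markings, and it has a finite symmetry group. A *tiling* is a covering of $\mathbf H^2$ by copies of the prototiles with disjoint interiors in which all touching pairs are allowed.

Mirror images can be listed as further prototiles. Rules of any finite range take this form after *collaring*, that is, after marking every tile with the pattern around it. Only finitely many patterns of a given diameter occur, so the space of tilings is compact. A set of tiles is *strongly aperiodic* if it admits a tiling, but no tiling with a symmetry of infinite order. Our results apply all the more if every nontrivial symmetry is forbidden.

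**Theorem 2.** *If the space of tilings by a set of tiles of $\mathbf H^2$ has a $G$-invariant probability measure, then some tiling has a symmetry of infinite order.*

*Proof.* Let $\Delta$ bound the diameters of the tiles. Choose $10^4$ geodesics through a point $o$. Let $F$ be generated by translations of a large length $L$ along them.

Suppose that $d(z_g,go)\leq\Delta$ for all $g\in F$, and join $z_g$ to $z_{gs}$ by a segment for every generator $s^{\pm1}$. For large $L$, the angles at the vertices are bounded below independently of $L$. The cyclic orders do not depend on the points $z_g$. By the usual ping-pong argument, every geodesic tree with such angles and with edges of length at least $L-2\Delta$ is properly embedded, if $L$ is large. We fix such an $L$.

A *marked tiling* is a tiling together with a choice, for every $g\in F$, of a tile containing $go$. Let $z_g$ be the circumcenter of this tile. We obtain a copy of $T$ in the plane. Color $g$ by the $G$-congruence class of the star of $z_g$, with its edges named by the generators, together with the tiles that meet this star. There are finitely many colors. The colorings of all marked tilings form a closed invariant set $X\subset A^F$.

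Choose a tile $t(\alpha)$ containing $o$ in every tiling $\alpha$, in a Borel way. The marking $g\mapsto g\,t(g^{-1}\alpha)$ is $F$-equivariant. It transfers the invariant measure to $X$. By Theorem 1 there is a consistent $\gamma$-periodic assembly $(x_f)$. Choose marked tilings $\alpha_f$ with colorings $x_f$ so that $\alpha_{\gamma f}=\gamma\alpha_f$.

The assembly gives every vertex a color. The colors of adjacent vertices prescribe the same length to their common edge. Laying out the stars one after another, we get a properly embedded geodesic tree $\widehat T$. The boundary of its face $\widehat f$ has the same lengths and angles as the boundary of $f$ in $\alpha_f$. Move $\alpha_f$ by the element of $G$ that identifies these faces. After that, the tilings of any two faces have the same tiles at every common point of these faces.

For $p\in\widehat f$, let $\mathcal T(p)$ be the set of tiles of $\alpha_f$ containing $p$. This set does not depend on the face. For a tile $t$, the points $p\in t$ with $t\in\mathcal T(p)$ form a closed set, since the faces are closed and locally finite. So do the points with $t\notin\mathcal T(p)$. As $t$ is connected, one of these sets is empty.

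Thus the union of all $\mathcal T(p)$ is a covering whose tiles at $p$ are exactly $\mathcal T(p)$. Any two touching tiles belong to a common $\alpha_f$, so this covering is a tiling. By periodicity, $\gamma$ acts on $\widehat T$ through an isometry of $\mathbf H^2$ which preserves the tiling. This isometry has infinite order. ∎

REMARK. By the examples of [BHRS], one cannot require the symmetry group in Theorem 2 to be cocompact.

Recall that a *subshift of finite type* is the set of all colorings of a group that avoid finitely many given finite patterns.

**Theorem 3.** *Let $\Gamma$ be a discrete cocompact group of isometries of $\mathbf H^2$. Every subshift of finite type over $\Gamma$ with an invariant probability measure contains a coloring that is fixed by an element of infinite order.*

*Proof.* Let $X$ be the subshift. It is conjugate to a subshift of finite type over any subgroup of finite index. So we may assume that $\Gamma\subset G$ is torsion free.

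Take as prototiles the copies of a Dirichlet polygon of $\Gamma$, each marked by an arrow and by a pattern of $X$ on a large ball. Allow the touching pairs that come from colorings in $X$. The tilings are then exactly the $G$-translates of the tilings defined by these colorings. An invariant measure on $X$ induces a $G$-invariant probability measure on $G\times_\Gamma X$, and hence on the space of tilings.

By Theorem 2, the tiling of some coloring has a symmetry of infinite order. This symmetry preserves the arrows, so it belongs to $\Gamma$ and fixes the coloring. ∎

Let $\Gamma$ be the Coxeter group generated by the set $S$ of reflections in the sides of a compact hyperbolic polygon. Its Davis complex is $\mathbf H^2$. Tilings by finitely many decorated chambers, such as the geometric resolutions of [DS], form subshifts of finite type over $\Gamma$.

A *weight function* assigns integers to the sides of the tiles, with opposite values on matching sides. A set of tiles is *unbalanced* if some weight function has a positive sum on every tile [BW].

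**Corollary 1.** *Every strongly aperiodic set of decorated chambers for $\Gamma$ becomes unbalanced after collaring.*

*Proof.* By Theorem 3, its subshift $X$ has no invariant probability measure. Consider the linear space of functions
$$\sum_{s\in S}\bigl(\phi_s(x)-\phi_s(sx)\bigr),\qquad \phi_s\in C(X).$$
By the Hahn–Banach theorem it contains a strictly positive function. After approximating and clearing denominators, we may take the $\phi_s$ locally constant and integer valued.

In the tiling $x$, give the $s$-side of the chamber $g$ the weight $\phi_s(g^{-1}x)-\phi_s(sg^{-1}x)$. This weight depends only on a collar of fixed radius. It changes sign when the side is seen from the chamber $gs$, and its sum over every chamber is positive. ∎

So in the hyperbolic plane the tile sets of [DS] can be strongly aperiodic only if their balance fails at some larger range.

QUESTION: Surface groups and groups with infinitely many ends have positive first $\ell^2$-Betti number. Can a finitely presented group with positive first $\ell^2$-Betti number have a strongly aperiodic subshift of finite type with an invariant probability measure?
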